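\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm2}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\G}{\mathbf{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Coxeter varieties and congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be a central division algebra of degree $n\geq 2$ over a global
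function field. We prove that the $S$-arithmetic subgroups of $\SL_1(D)$ have
the congruence subgroup property when $D$ splits at two places of $S$. One
split place is enough when $n\geq 3$ and $D$ is sufficiently ramified. This
settles Serre's congruence subgroup conjecture for quaternion algebras in
positive characteristic, and yields cocompact lattices in $\SL_n(\FF_q((z)))$
with the congruence subgroup property.
\end{abstract}

\section*{Introduction}

Let $F$ be the function field of a smooth, projective, geometrically connected
curve $X$ over $\FF_q$, and let $\G$ be an absolutely almost simple, simply
connected group over $F$. Let $S$ be a finite non-empty set of places, at each
of which $\G$ is isotropic, and let $\cO_S$ be the ring of $S$-integers. The
group $\G(\cO_S)$ has the \emph{congruence subgroup property} if each of its
subgroups of finite index contains a congruence subgroup.

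Serre's conjecture \cite{Se} predicts that this holds, up to a finite error,
as soon as the sum of the ranks of $\G$ at the places of $S$ is at least $2$.
There are two very different situations.
\begin{itemize}
\item \emph{The isotropic case.} Here one can argue with unipotent elements.
The conjecture is known by the work of Bass, Milnor, Serre, Raghunathan and
others \cite{BMS,Se,Ra}.
\item \emph{The anisotropic case.} Here $\G$ is of type A \cite{Ha} and
$\G(\cO_S)$ is a cocompact lattice. The inner forms are the groups $\SL_1(D)$
of elements of reduced norm one in a division algebra $D$. For these the
conjecture has remained open (see the survey \cite{PR1}), and we know of no
finite set $S$ for which it had been established over a function field. The
closest result is due to Prasad and Rapinchuk \cite{PR2}, who treat infinite
sets $S$ containing a generalized arithmetic progression.
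\end{itemize}

Let $D$ have centre $F$ and degree $n\geq 2$, and write $\{a\}\in[0,1)$ for the
representative of $a\in\mathbb{Q}/\mathbb{Z}$. We shall work under one of the
following assumptions.

\medskip
\noindent
\begin{tabular}{cp{11.5cm}}
$\mathbf{(A)}$ & $D$ splits at two places of $S$.\\[4pt]
$\mathbf{(B)}$ & $D$ splits at one place of $S$, $n\geq 3$, and
$\sum_u\{m\,\mathrm{inv}_u(D)\}>1$ for all integers $0<m<n$, the sum being
over all places $u$.
\end{tabular}

\medskip
\noindent The inequalities in (B) hold, for instance, if $D$ remains a division
algebra at more than $n$ places.

\begin{thm2}
Let $\G=\SL_1(D)$. If $\mathrm{(A)}$ or $\mathrm{(B)}$ holds, then every
subgroup of finite index in $\G(\cO_S)$ contains a congruence subgroup.
\end{thm2}

There is no condition on $q$ or on the order of the finite quotients. For
$n=2$ the theorem covers all the cases of Serre's conjecture. For $n$ prime it
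covers all of them unless $|S|=1$ and $D$ ramifies at no more than $n$ places.
It does not settle the conjecture for every anisotropic group, and
Remark~\ref{rmk:left} lists what is left.

The method is modelled on Dudas's study of torsion in the cohomology of Coxeter
varieties \cite{Du}. There, an affine variety lies in a smooth compactification
whose boundary is assembled from smaller Coxeter varieties \cite{Lu}, and
whatever the boundary cannot detect is confined to the middle degree. We apply
this principle in degree one, with finite \'etale covers instead of cohomology
classes. Our smooth projective variety is a special fibre of a moduli space of
shtukas, and its \emph{basic locus} plays the part of the boundary. This locus
is assembled from compactified Coxeter varieties along the Bruhat--Tits
building of $\SL_n$. Its complement is a union of affine strata of dimension at
least $n$. The basic locus therefore detects isomorphisms between covers and,
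for $n\geq3$, the covers themselves.

A finite quotient of $\G(\cO_S)$ gives a cover of a fibre lying above $S$. We
deform it to a fibre above almost every other place $w$, where it turns out to
be invariant under isogenies. This forces the finite quotient to extend to the
$(S\cup\{w\})$-arithmetic group, and the theorem of Prasad and Rapinchuk
concludes.

Several ingredients come from elsewhere. The use of supersingular points to
study covers of modular curves goes back to Ihara \cite{Ih}. The description of
basic loci by Deligne--Lusztig varieties follows Vollaard--Wedhorn \cite{VW}
and G\"ortz--He \cite{GH}. Our sections are analogues of the Hasse invariants
of \cite{It,GK}, and Boyer \cite{Bo} used affine Newton strata to control
torsion in the cohomology of Shimura varieties. The twisted shtukas needed for
(A) are a variant of constructions in \cite{LRS,St,Sp}, and their special fibre
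is analysed as in Drinfeld's uniformization \cite{Dr}.

Section~\ref{sec1} reduces the theorem to an extension problem and collects
what we need about covers. Section~\ref{sec2} studies the basic locus and shows
that isogenies act on every cover. Section~\ref{sec3} solves the extension
problem.

\section{Preliminaries}\label{sec1}

\subsection{Arithmetic methods}

From now on $\G=\SL_1(D)$, and $R$ is the set of places where $D$ ramifies. In
view of Lemma~\ref{lem:enlarge} below, we may take $S=\{v_1,v_2\}$ in case (A)
and $S=\{v\}$ in case (B), these places being split.

Fix a sheaf of orders $\cD$ in $D$, maximal outside $S$, and a non-zero
effective divisor $N$ disjoint from $R\cup S$. For $u\notin S$, let $K_u$ be
the group of elements of $\cD_u$ which have reduced norm one and are congruent
to $1$ modulo $N$. For a set $W$ of places disjoint from $R\cup S\cup N$, put
\[
\Gamma^W=\{\gamma\in\G(F)\mid \gamma\in K_u\text{ for all }u\notin S\cup W\}.
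\]
We abbreviate $\Gamma^\varnothing$ to $\Gamma$ and $\Gamma^{\{w\}}$ to
$\Gamma^w$. We shall use strong approximation \cite{Pr} and the following
result.

\begin{thm}[Prasad--Rapinchuk]\label{thm:PR}
If $W$ contains all but finitely many places, then every subgroup of finite
index in $\Gamma^W$ contains a congruence subgroup of $\Gamma^W$.
\end{thm}

This is the case of \cite[Theorem B]{PR2} in which the set of places is
cofinite and contains no anisotropic place. The hypothesis of that theorem is
the Margulis--Platonov conjecture, which is known for $\SL_1(D)$ over any
global field \cite{RSS,Rap}. Its proof relies on the classification of finite
simple groups.

The next argument is in the spirit of the criterion by commuting lifts in
\cite{PR2}.

\begin{prop}\label{prop:criterion}
Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$, and put
$E=\Gamma/\Gamma'$. Assume that for all but finitely many $w$, the action of
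$\Gamma$ on the set $E$ extends to $\Gamma^w$. Then $\Gamma'$ contains a
congruence subgroup.
\end{prop}

\begin{proof}
Let $W$ be the set of these places $w$. Let $\widehat G$ be the completion of
$\G(F)$ for the topology defined by the subgroups of finite index in $\Gamma$,
and denote closures in $\widehat G$ by hats. Strong approximation gives an
exact sequence
\[
1\longrightarrow\Theta\longrightarrow\widehat G
\overset{\pi}{\longrightarrow}\G(\mathbb{A}^S)\longrightarrow1 .
\]
The groups $\widehat\Gamma$, $\widehat\Gamma^w$ and $\widehat\Gamma^W$ are the
preimages of the open subgroups defined by the same local conditions. Put
$\Theta_0=\Theta\cap\widehat\Gamma'$.

For $w\in W$, the action of $\Gamma^w$ on $E$ extends by continuity to
$\widehat\Gamma^w$. Let $G_w$ be the subgroup of $\pi^{-1}(\G(F_w))$ which acts
trivially. It is normal in $\widehat\Gamma^w$, and $G_w\cap\Theta=\Theta_0$. It
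maps onto $\G(F_w)=\SL_n(F_w)$, because this group has no proper subgroup of
finite index. Thus $\widehat\Gamma^W$ is generated by $\widehat\Gamma$ and the
$G_w$, and it normalizes $\Theta_0$.

We now work modulo $\Theta_0$. Then $\Theta$ is finite, $G_w\simeq\SL_n(F_w)$,
and $G_w$ commutes with $\Theta$. If $w'\neq w$ and $b\in G_{w'}$, the map
$a\mapsto[a,b]$ is a homomorphism from $G_w$ to $\Theta$, hence is trivial. So
the $G_w$ commute with one another. The subgroup
$J=\widehat\Gamma'\prod_wG_w$, where only finite products are allowed, is
therefore normal in $\widehat\Gamma^W=\widehat\Gamma J$.

If a product $\prod g_w$ lies in $\widehat\Gamma$, then $\pi(g_w)\in K_w$ for
each $w$. So $g_w$ lies in $\widehat\Gamma\cap G_w$, which is contained in
$\widehat\Gamma'$. Hence $J\cap\widehat\Gamma=\widehat\Gamma'$, and the
homomorphism $\Gamma\to E$ extends to $\Gamma^W$. We apply Theorem~\ref{thm:PR}
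to the kernel of this extension.
\end{proof}

\begin{lem}\label{lem:enlarge}
Let $S\subset S'$ be finite sets of places at which $\G$ is isotropic. If
$\G(\cO_S)$ has the congruence subgroup property, then so does $\G(\cO_{S'})$.
\end{lem}

\begin{proof}
A subgroup $\Delta$ of finite index in $\G(\cO_{S'})$ contains $\G(F)\cap K$
for some compact open subgroup $K$ of $\G(\mathbb{A}^S)$. By strong
approximation, its closure $\overline\Delta=\Delta K$ is open and
$\Delta=\G(F)\cap\overline\Delta$. For $u\in S'\smallsetminus S$, the group
$\overline\Delta$ meets $\G(F_u)$ in a subgroup of finite index. Since $\G$ is
isotropic at $u$, it contains $\G(F_u)$. So $\Delta$ is defined by congruence
conditions outside $S'$.
\end{proof}

\subsection{Geometric methods}

A \emph{cover} is a finite \'etale morphism, not necessarily surjective. All
the schemes below are noetherian.

\begin{prop}\label{prop:covers}
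\begin{enumerate}
\item[\rm(i)] Covers and their morphisms descend along proper surjective
morphisms. They are insensitive to finite universal homeomorphisms.
\item[\rm(ii)] A proper scheme over a henselian local ring has the same covers,
and the same open and closed subsets, as its closed fibre.
\item[\rm(iii)] If $P\to C$ is proper and flat with geometrically reduced
fibres, then the connected components of the geometric fibres form a cover of
$C$.
\item[\rm(iv)] Let $P$ be a projective local complete intersection of pure
dimension at least $3$ over a field. Then $P$ has the same covers as any ample
effective Cartier divisor on it.
\item[\rm(v)] On an irreducible projective variety of dimension greater than
$r$, the common zero set of $r$ sections of powers of an ample line bundle is
non-empty and connected.
\end{enumerate}
\end{prop}

See \cite[IX.3--4]{SGA1} for (i), \cite[XII.5]{SGA4} for (ii),
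\cite[X.1.2]{SGA1} for (iii), \cite[X.3.4, XII.3.5]{SGA2} for (iv) and
\cite[Theorem 2.1]{FL} for (v). The last assertion holds over any field, since
the geometric components are conjugate.

\begin{lem}\label{lem:sections}
Let $P$ be smooth and projective, of pure relative dimension $\delta$, over a
complete discrete valuation ring $\cO$. Let $\xi_1,\dots,\xi_r$ be sections of
powers of an ample line bundle on $P$, with $r<\delta$. Assume that their common
zero set $Z$ in the closed fibre has dimension at most $\delta-r$. Let $H$ be a
normal scheme, proper over $P$ and flat over $\cO$, whose generic fibre is a
cover of that of $P$. Then for any cover of $H$, each section over the preimage
$H_Z$ of $Z$ extends uniquely to $H$.
\end{lem}

\begin{proof}
A section is an open and closed subset of degree one, and a cover of $H$
satisfies the same hypotheses as $H$. So it suffices to show that $H_Z$ is
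non-empty and connected when $H$ is integral. By Stein factorization we may
assume that $H$ is finite over $P$.

Let $V\subset H$ be the common zero set of the $\xi_i$. Its components have
dimension at least $\delta+1-r$, so none of them lies in the closed fibre
$H_Z$. Hence $V$ is the closure of its generic fibre, which is non-empty and
connected by Proposition~\ref{prop:covers}(v). We conclude by
Proposition~\ref{prop:covers}(ii).
\end{proof}

\section{General results on the basic locus}\label{sec2}

\subsection{Varieties of shtukas}

Let $\FF$ be an algebraic closure of $\FF_q$. For an $\FF$-scheme $T$, we write
$X\times T$ for the product over $\FF_q$ and $\tau$ for pull-back by the $q$-th
power Frobenius of $T$. In case (B) we take $\cD$ to be maximal everywhere. In
case (A) we take it to be an Iwahori order at $v_1$ and $v_2$, and we fix points
$\bar v_1,\bar v_2\in X(\FF)$ above these places.

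A \emph{bundle} over $T$ is a right $\cD\boxtimes\cO_T$-module on $X\times T$,
locally free of rank one, with a trivialization on $N\times T$. Consider its
completion at a point of $X(\FF)$ above a split place with uniformizer $z$. If
$\cD$ is maximal there, Morita equivalence turns this completion into a locally
free $\cO_T[[z]]$-module of rank $n$, which we call the \emph{lattice} at that
point. At an Iwahori place we get a chain of lattices $(L_i)_{i\in\mathbb{Z}}$,
with invertible quotients $L_{i+1}/L_i$ and $L_{i+n}=z^{-1}L_i$. The
\emph{volume} of a lattice is its signed index relative to a fixed one.

In case (B) we put $\theta\cE=\tau\cE$. In case (A), we obtain $\theta\cE$ from
$\tau\cE$ by renumbering two chains: we replace $L_i$ by $L_{i+1}$ at
$\bar v_1$, and by $L_{i-1}$ at $\bar v_2$. In both cases $\theta$ preserves the
degree, and it is an endomorphism of the smooth stack of bundles with zero
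differential.

Let $X^\circ=X_\FF\smallsetminus(R\cup N)$. A \emph{shtuka} over $T$ with
\emph{legs} $x,y\in X^\circ(T)$ is a diagram of injections of bundles
\[
\cE\overset{j}{\longrightarrow}\cE'\overset{t}{\longleftarrow}\theta\cE ,
\qquad\deg\cE=\deg\cD ,
\]
compatible with the trivializations. We require $\coker j$ and $\coker t$ to be
locally free of rank $n$ on the graphs of $x$ and $y$ respectively. Shtukas form
a stack $\Sht$ over $X^\circ\times X^\circ$.

\begin{prop}\label{prop:sht}
\begin{enumerate}
\item[\rm(i)] The open part of $\Sht$ where $\cE$ lies in a given bounded open
family is a quasi-projective scheme if $N$ is large enough.
\item[\rm(ii)] $\Sht$ is smooth of relative dimension $2n-2$ where the legs
avoid the Iwahori places. In case $\mathrm{(A)}$ it is flat, with geometrically
reduced fibres, over a neighbourhood of $(\bar v_1,\bar v_2)$.
\item[\rm(iii)] In case $\mathrm{(B)}$, $\Sht$ is proper over
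$X^\circ\times X^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
The stack of bundles has property (i), by \cite[I.2]{Laf} or
\cite[\S\S4--5]{LRS}; Iwahori structures only add flag bundles. The stack of
diagrams $\cE\subset\cE'\supset\cE''$ is projective over it, and $\Sht$ is
defined there by the equation $\cE''=\theta\cE$. This gives (i).

\'Etale locally, the stack of diagrams is the product of the stack of bundles
$\cE''$ with a local model. Each modification contributes a factor
$\mathbb{P}^{n-1}$ to the local model if its leg avoids the Iwahori places. Near
$\bar v_i$ it contributes Drinfeld's semistable family, with local equation
$u_0\cdots u_{n-1}=z$ (see \cite{Dr} and \cite[Chapter 3]{RZ}). Since $\theta$
has zero differential, the equation $\cE''=\theta\cE$ defines a subscheme which
is \'etale over the local model, as in \cite[Theorem 2.20]{Va}. This gives (ii).

Finally, (iii) is Lau's criterion \cite[Theorem A]{Lau} for the coweights
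$(1,0,\dots,0)$ and $(0,\dots,0,-1)$. It states that properness is equivalent to
the inequalities in (B).
\end{proof}

Let $w$ be a place outside $R\cup N$ at which $\cD$ is maximal. A
\emph{$w$-isogeny} between two shtukas over $T$ with the same legs is an
isomorphism of diagrams over $(X\smallsetminus w)\times T$ which respects the
trivializations. Let $\cH_m$ classify the $w$-isogenies which, together with
their inverses, have poles of order at most $m$ along $w$.

\begin{lem}\label{lem:hecke}
$\cH_m$ is finite over $\Sht\times_{X^\circ\times X^\circ}\Sht$. In particular
$\Sht$ is separated. Where the legs avoid $w$, both projections $\cH_m\to\Sht$
are \'etale.
\end{lem}

\begin{proof}
The first morphism is affine and of finite type, so we check the valuative
criterion. Let $T$ be the spectrum of a discrete valuation ring, and let $f$ be
an isogeny over its generic point. Let $a$ be the valuation of $f$ at the
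generic point of the closed fibre of $X\times T$. The maps $j$ and $t$ are
isomorphisms there, so $f$ and $\theta f$ have the same valuation. Thus $a=qa$
and $a=0$. Since $X\times T$ is normal, $f$ extends, and so does its inverse.
The case $m=0$ gives separatedness. If the legs avoid $w$, an isogeny amounts to
a lattice in the \'etale local system of Frobenius invariants at $w$, which
gives the last assertion.
\end{proof}

A \emph{compact family} consists of a connected scheme $C$, \'etale and of
finite type over $X^\circ\times X^\circ$, and an open subscheme $\cP$ of
$\Sht_C$ which is projective and flat over $C$ with geometrically reduced
fibres. By Lemma~\ref{lem:hecke}, $\cP$ is also closed in $\Sht_C$.

Let $Y$ be a cover of a fibre of $\cP$, or of a closed subset of a fibre. A
\emph{$w$-structure} on $Y$ attaches an isomorphism $s_1^*Y\to s_2^*Y$ to every
$w$-isogeny $s_1\to s_2$ between $T$-points of this fibre or subset. These
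isomorphisms must be compatible with base change and composition.

Finally, a bundle $\cF$ over $\FF$ with an isomorphism $\theta\cF\simeq\cF$ is
called \emph{constant}. We shall use two facts about constant bundles.
\begin{itemize}
\item \emph{Finiteness.} A bounded family contains only finitely many of them.
Indeed, the stack of fixed points of $\theta$ is \'etale over $\FF$.
\item \emph{Rigidity.} Over a connected scheme $T$, a meromorphic map
$\cF_1\to\cF_2$ with poles above finitely many places, which commutes with
$\theta$, comes from $\FF$. Indeed, the space of maps with given poles has a
basis of fixed vectors by Lang's theorem, and the $\tau$-invariant functions on
$T$ form the field $\FF_q$.
\end{itemize}
Rigidity holds for the same reason for bundles defined over $\FF_q$, with $\tau$
in place of $\theta$.

\subsection{Coxeter varieties in the basic locus}\label{sec:basic}

Until the end of Section~\ref{sec2} we fix a compact family $\cP\to C$ and a
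point $c\in C(\FF)$ whose legs $x$ and $y$ both lie above $w$. Let $d$ be the
degree of $w$, let $Q=q^d$, and let $z$ be a uniformizer at $w$. Write
$x=\tau^ey$ with $0\leq e<d$.

Iterating the diagram of a shtuka gives inclusions
$\theta^i\cE\subset\theta^i\cE'\supset\theta^{i+1}\cE$, which are isomorphisms
away from $\tau^ix$ and $\tau^iy$ respectively. Let $M_i$ and $M_i'$ be the
lattices of $\theta^{id}\cE$ and $\theta^{id}\cE'$ at $x$. On $\cP_c$ we then
have
\[
M_i\subset M_i'\supset M_{i+1},\qquad
M_i'/M_i=\lambda^{Q^i},\qquad M_i'/M_{i+1}=\mu^{Q^i},
\]
where $\lambda$ and $\mu$ are line bundles such that
\begin{equation}\label{eq:lambda}
\lambda^n\simeq\det\coker j,\qquad\mu^n\simeq(\det\coker t)^{q^e}.
\end{equation}

At a point $s\in\cP_c(\FF)$, these are lattices in an $n$-dimensional space over
$\FF((z))$. This space has a bijection $\phi$, semilinear for the $Q$-th power
Frobenius, such that $M_i=\phi^iM_0$ and $M_i'=\phi^iM_0'$. We use these
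formulas for all $i\in\mathbb{Z}$. Note that $\phi$ preserves volumes.

The lattices of $\cE$ at the other points above $w$ are Frobenius twists of
$M_0$ or $M_0'$. Hence the $w$-isogenies with source $s$ correspond to the pairs
of lattices $(M,M')$ such that $M$ has the volume of $M_0$, and both $M$ and
$\phi M$ have colength one in $M'$.

\begin{lem}\label{lem:basic}
The following conditions on $s$ are equivalent:
\begin{enumerate}
\item[\rm(i)] $\phi$ stabilizes some lattice;
\item[\rm(ii)] $zM_i'\subset M_0$ for all $i\in\mathbb{Z}$;
\item[\rm(iii)] $zM_i'\subset M_0$ for $n+1$ consecutive integers $i$.
\end{enumerate}
When they hold, there is a $\phi$-stable lattice $\Lambda$ with
$\Lambda\subset M_0\subset M_0'\subset z^{-1}\Lambda$.
\end{lem}

\begin{proof}
Assume (iii) for $i=a,\dots,a+n$, and put $\Sigma_k=M_a'+\dots+M_{a+k}'$. The
lattices $\Sigma_0\subset\dots\subset\Sigma_n$ lie in $z^{-1}M_0$, in which
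$\Sigma_0$ has colength $n-1$. So $\Sigma_k=\Sigma_{k+1}$ for some $k$. Then
$\phi\Sigma_k\subset\Sigma_k$, with equality because of the volumes. Thus
$\Sigma_k$ contains every $M_i'$. This gives (i), (ii) and the last assertion,
with $\Lambda=z\Sigma_k$. Clearly (ii) implies (iii).

Assume (i). Then $\Sigma=\sum_{i\geq0}M_i'$ is a lattice. It is $\phi$-stable,
so it contains every $M_i'$. If (ii) fails, let $a\geq1$ be minimal with
$zM_a'\not\subset M_0$. We have $zM_a'\subset M_1\subset M_0'$, and therefore
$M_0'\subset M_0+z\Sigma$. Applying $\phi^i$ gives
\[
M_i'\subset M_i+z\Sigma\subset M_{i-1}'+z\Sigma .
\]
Hence $\Sigma=M_0+z\Sigma$, and $\Sigma=M_0$ by Nakayama's lemma. This is
absurd, since $M_0'\neq M_0$.
\end{proof}

The points satisfying these conditions form the \emph{basic locus}
$Z\subset\cP_c$. It is closed by (iii), and stable under $w$-isogenies by (i).

Let $V$ be a vector space of dimension $m\geq1$ over $\FF_Q$, and let $\sigma$
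be the Frobenius of $V\otimes\FF$. For $0\leq k<m$, put
\[
Z(V,k)=\{V_k\subset V_{k+1}\subset V\otimes\FF\mid
\dim V_i=i,\ \sigma V_k\subset V_{k+1}\}.
\]
Let $\Omega\subset\mathbb{P}(V)$ be the complement of the rational hyperplanes.
This is the Coxeter variety of $\mathrm{GL}(V)$, and $Z(V,k)$ compactifies it up
to a universal homeomorphism.

\begin{lem}\label{lem:coxeter}
$Z(V,k)$ is smooth, connected and simply connected, of dimension $m-1$.
\end{lem}

\begin{proof}
The variety of triples $V_k\subset V_{k+1}\supset V_k'$ is smooth of relative
dimension $m-1$ over the Grassmannian of the $V_k'$. Since $\sigma$ has zero
differential, the equation $V_k'=\sigma V_k$ defines a smooth variety of pure
dimension $m-1$. We may assume $k\geq1$, as $Z(V,0)=\mathbb{P}(V)$.

Consider the points at which $V_k$ contains a non-zero rational subspace, or
$V_{k+1}$ lies in a proper rational subspace. They belong to finitely many
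varieties $Z(V',k')$ with $\dim V'<m$. So the remaining points form a dense open
set $Z'$.

At a point of $Z'$, put $U_i=V_k\cap\sigma^{-1}V_k\cap\dots\cap\sigma^{-i}V_k$.
By induction, $U_{i+1}=U_i\cap\sigma^{-1}U_i$ has codimension at most one in
$U_i$. Equality $U_{i+1}=U_i$ would make $U_i$ rational, hence zero. So
$\ell=U_{k-1}$ is a line. The lines $\ell,\dots,\sigma^k\ell$ are independent,
since otherwise they would span a rational subspace of $V_k$. Thus
\[
V_k=\ell+\dots+\sigma^{k-1}\ell,\qquad V_{k+1}=\ell+\dots+\sigma^k\ell,
\]
and $\ell\in\Omega$. These formulas define a bijective morphism $\Omega\to Z'$.

It follows that $Z(V,k)$ is irreducible and receives a dominant, purely
inseparable rational map from $\mathbb{P}(V)$. This map is defined outside a
closed set of codimension at least two, whose complement is simply connected by
purity. So any cover of $Z(V,k)$ splits at the generic point, and is therefore
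trivial.
\end{proof}

Let $s\in Z(\FF)$. The $\phi$-stable lattices $\Lambda$ at $s$ are the lattices
of an $n$-dimensional space over $F_w$. Each of them defines a constant bundle
$\cF$ which agrees with $\cE$ away from $w$. Let $Z_\Lambda$ be the reduced
projective variety of shtukas such that
\[
\cF\subset\cE\subset\cE'\subset\cF(w),
\]
with $j$ and $t$ induced by the inclusions. The pair $(M,M')$ defines a
bijective morphism from $Z_\Lambda$ to $Z(V,k)$. Here $V$ is the space of
rational vectors of $z^{-1}\Lambda/\Lambda$, and $k$ is the volume of $M_0$
relative to $\Lambda$. We only consider those $\Lambda$ for which $0\leq k<n$.
They represent the vertices of the Bruhat--Tits building $\mathcal{B}_s$ of
$\SL_n(F_w)$.

A simplex of $\mathcal{B}_s$ is a chain
$\Lambda_1\subset\dots\subset\Lambda_r\subset z^{-1}\Lambda_1$ of such lattices.
The intersection of the corresponding $Z_{\Lambda_i}$ is described in the same
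way, with $z^{-1}\Lambda_1/\Lambda_r$ in place of $z^{-1}\Lambda/\Lambda$. By
Lemma~\ref{lem:coxeter}, it is non-empty, connected and simply connected.

Since $\mathcal{B}_s$ is connected and $\cP_c$ is open and closed in $\Sht_c$,
all the $Z_\Lambda$ map to $Z$. By Lemma~\ref{lem:basic} and the finiteness of
constant bundles, $Z$ is the union of the images of finitely many varieties of
this kind. In particular $\dim Z\leq n-1$.

\begin{prop}\label{prop:onZ}
Every cover $Y$ of $Z$ has a $w$-structure.
\end{prop}

\begin{proof}
Fix $s\in Z(\FF)$. To each simplex of $\mathcal{B}_s$ we attach the set of
sections of $Y$ over the corresponding intersection. The restriction maps are
bijective, so we obtain a local system on $\mathcal{B}_s$. It is constant, since
the building is contractible. Let $Y[s]$ be its set of global sections.

A $w$-isogeny $f\colon s\to s'$ defines a point of some $Z_\Lambda$, and
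evaluation at this point gives a bijection $Y[s]\to Y_{s'}$. If the point also
lies on $Z_{\Lambda'}$, then it lies on $Z_{\Lambda\cap\Lambda'}$, and
$\Lambda\cap\Lambda'$ is equal or adjacent to both $\Lambda$ and $\Lambda'$. So
the bijection does not depend on $\Lambda$. We attach to $f$ the composite
$Y_s\simeq Y[s]\simeq Y_{s'}$. Since $f$ identifies $\mathcal{B}_s$ with
$\mathcal{B}_{s'}$, this rule is compatible with composition.

It remains to see that the rule is algebraic. Let $f\colon s_1\to s_2$ be an
isogeny between $T$-points of $Z$, with $T$ a variety. By
Proposition~\ref{prop:covers}(i) we may make a proper surjective base change. So
we may assume that $T$ is connected and that each $s_i$ factors through the
variety attached to a constant bundle $\cF_i$. By rigidity, $f$ comes from a
single isogeny $\cF_1\to\cF_2$. The two varieties thus correspond to two fixed
vertices of one building. The covers $s_i^*Y$ are trivial, and the bijections
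defined above are constant along $T$.
\end{proof}

\subsection{The complement of the basic locus}

We now show that $Z$ is cut out by the expected number of ample divisors.

\begin{lem}\label{lem:ample}
The line bundle $\omega=(\det\coker j)^{-3}\otimes(\det\coker t)^2$ is ample on
$\cP_c$.
\end{lem}

\begin{proof}
Choose a line bundle $\cO(1)$ on $X$ such that, at every point of $\cP_c$, the
bundles $\cE(1)$ and $\cE'(1)$ are generated by their sections and have no
$H^1$. Enlarging $N$ away from $w$ replaces $\cP_c$ by a surjective cover, which
does not affect ampleness. All the vector bundles occurring in this proof vary
in bounded families independent of $N$. We may therefore assume that a
homomorphism between two of them is zero if it vanishes on $N$.

Restriction to $N$ embeds $H^0(\cE(1))$ and $H^0(\cE'(1))$ in a fixed vector
space. This defines a morphism from $\cP_c$ to a product of two Grassmannians,
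and we claim that it is injective. Suppose that $\cE_1$ and $\cE_2$ give the
same subspace $U$. The kernel of $U\otimes\cO\to\cE_1(1)$ maps to $\cE_2(1)$ by
a homomorphism which vanishes on $N$, hence by zero. By symmetry we obtain an
isomorphism $\cE_1\simeq\cE_2$ respecting the trivializations. The same holds
for $\cE_1'$ and $\cE_2'$. Compatibility with $\cD$, $j$ and $t$ can be tested
on $N$, and the claim follows.

The morphism is therefore finite. If $\cL=\det H^0(\cE(1))^{-1}$ and
$\cL'=\det H^0(\cE'(1))^{-1}$, then $\cL^a\otimes\cL'^b$ is ample for all
$a,b>0$. We have
\[
\det\coker j\simeq\cL\otimes\cL'^{-1},\qquad
\det\coker t\simeq\cL^q\otimes\cL'^{-1}\quad\text{up to torsion.}
\]
No torsion occurs in case (B). In case (A), renumbering the chain at $\bar v_i$
contributes $\varepsilon^{\pm1}$, where $\varepsilon=\det(L_0/zL_0)$. This line
bundle does not depend on the numbering. Since the legs avoid $v_i$, it is
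isomorphic to its $q^{\deg v_i}$-th power, so it is indeed torsion. We conclude
that $\omega\simeq\cL^{2q-3}\otimes\cL'$ up to torsion, and $2q-3>0$.
\end{proof}

\begin{prop}\label{prop:ci}
There are sections $\xi_2,\dots,\xi_n$ of powers of $\omega$ on $\cP_c$ whose
common zero set is $Z$.
\end{prop}

\begin{proof}
For $a,b\geq1$, let $P_{a,b}\subset\cP_c$ be the reduced closed subscheme on
which
\[
zM_i'\subset M_0\quad(0\leq i<a),\qquad zM_0'\subset M_i\quad(1\leq i\leq b).
\]
At a closed point, this says that $zM_i'\subset M_0$ for $-b\leq i<a$. So
$P_{1,1}=\cP_c$, and $P_{a,b}=Z$ for $a+b>n$ by Lemma~\ref{lem:basic}.

On $P_{a,b}$ we have $zM_a'\subset M_1\subset M_0'$ and
$zM_a\subset zM_{a-1}'\subset M_0$. We also have $zM_0'\subset M_b\subset M_b'$
and $zM_1\subset zM_1'\subset M_{b+1}$. Multiplication by $z$ therefore induces
maps
\[
h_a\colon M_a'/M_a\longrightarrow M_0'/M_0,\qquad
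g_b\colon M_0'/M_1\longrightarrow M_b'/M_{b+1}.
\]
These are sections of $\lambda^{1-Q^a}$ and $\mu^{Q^b-1}$, with zero sets
$P_{a+1,b}$ and $P_{a,b+1}$. By \eqref{eq:lambda}, a suitable product of
positive powers of $h_a$ and $g_b$ is a section $\xi_{a,b}$ of a positive power
of $\omega$. We can take the same power for all $(a,b)$ with $a+b\leq n$.

Let $P^{(k)}$ be the reduced union of the $P_{a,b}$ with $a+b=k$. Two of these
subschemes meet only inside $P^{(k+1)}$, and the zero set of $\xi_{a,b}$ is
$P_{a,b}\cap P^{(k+1)}$. The conductor of the finite morphism
$\coprod_{a+b=k}P_{a,b}\to P^{(k)}$ is supported on $P^{(k+1)}$. Hence high
powers of the $\xi_{a,b}$ glue to a section on $P^{(k)}$ with zero set
$P^{(k+1)}$. By Lemma~\ref{lem:ample} and Serre's vanishing theorem, a further
power extends to a section $\xi_k$ on $\cP_c$. Since $P^{(2)}=\cP_c$ and
$P^{(n+1)}=Z$, the result follows.
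\end{proof}

The strata $P^{(k)}\smallsetminus P^{(k+1)}$ are thus affine. Recall that
$\cP_c$ is smooth of pure dimension $2n-2$ and that $\dim Z\leq n-1$. An ample
divisor lowers the dimension of a projective variety by at most one. So the zero
scheme of $\xi_2,\dots,\xi_{k-1}$ is a local complete intersection of pure
dimension $2n-k$. Applying Proposition~\ref{prop:covers}(iv) for $k=2,\dots,n$,
we obtain the following.

\begin{cor}\label{cor:lefschetz}
If $n\geq3$, every cover of $Z$ extends to a cover of $\cP_c$.
\end{cor}

\subsection{Isogenies act on covers}

The next result holds for all $n\geq2$. It carries information from the fibre
above $w$ to the other fibres.

\begin{thm}\label{thm:isogenies}
Let $Y$ be a cover of $\cP$, and assume that $C$ has a point $c$ with both legs
above $w$. Then for every $c'\in C(\FF)$ whose legs avoid $w$, the cover
$Y_{c'}$ has a $w$-structure.
\end{thm}

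\begin{proof}
We restrict $\cH_m$ to $\cP\times_C\cP$, with projections $p_1$ and $p_2$. A
$w$-structure is a section of the cover $\mathrm{Isom}(p_1^*Y,p_2^*Y)$ over each
$\cH_m$. These sections must be compatible with the inclusions
$\cH_m\subset\cH_{m+1}$ and the composition maps
$\cH_m\times_\cP\cH_{m'}\to\cH_{m+m'}$. Each compatibility is an equality of
sections of a cover.

Let $\cO$ be a power series ring in one variable over $\FF$. Choose a morphism
$\mathrm{Spec}\,\cO\to C$ sending the closed point to $c$ and the generic point
to the generic point. The line bundle $\omega$ is ample on $\cP_\cO$, so powers
of the sections $\xi_k$ of Proposition~\ref{prop:ci} lift to $\cP_\cO$.

Let $H$ be the normalization of the closure of the generic fibre of
$(\cH_m)_\cO$. By Lemma~\ref{lem:hecke}, it satisfies the hypotheses of
Lemma~\ref{lem:sections} with respect to $p_1$, with $\delta=2n-2$ and $r=n-1$.
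Since $Z$ is stable under isogenies, both projections send $H_Z$ to $Z$.
Proposition~\ref{prop:onZ} gives a section of $\mathrm{Isom}(p_1^*Y,p_2^*Y)$
over $H_Z$, and this section extends uniquely to $H$.

Lemma~\ref{lem:sections} applies in the same way to $\cH_m\times_\cP\cH_{m'}$.
The inclusions, projections and composition maps lift to the normalizations,
because they are \'etale on the generic fibres. The required equalities hold
above $Z$, so they hold everywhere by uniqueness. We obtain a $w$-structure on
the geometric generic fibre of $Y$.

Let $C'\subset C$ be the connected open set where the legs avoid $w$. Over $C'$,
the schemes $\cH_m$ and $\cH_m\times_\cP\cH_{m'}$ are proper and \'etale over
$\cP$, so they are covers of $\cP$. Proposition~\ref{prop:covers}(iii) applies
to them and to all their covers. An \'etale path in $C'$ from the geometric
generic point to $c'$ therefore identifies the connected components of the two
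fibres, functorially and preserving degrees. It thus identifies sections of
covers, and it carries the $w$-structure to $Y_{c'}$.
\end{proof}

\section{Finite quotients of $\Gamma$}\label{sec3}

We now attach a cover to a finite quotient $E$ of $\Gamma$, and we check the
hypothesis of Proposition~\ref{prop:criterion}. In case (A) we put
$c_0=(\bar v_1,\bar v_2)$ and $Z_0=\Sht_{c_0}$. In case (B) we choose $\bar v$
above $v$, we put $c_0=(\bar v,\bar v)$, and we let $Z_0$ be the basic locus of
$\Sht_{c_0}$.

\subsection{The fibre above $S$}

A family of shtukas in $Z_0$ is called \emph{rational} if, over
$X\smallsetminus S$, it comes from a single bundle defined over $\FF_q$,
compatibly with Frobenius.

\begin{lem}\label{lem:rational}
$Z_0$ is the union of the images of finitely many rational families with
projective base. The underlying bundles lie in a bounded family which does not
depend on $N$.
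\end{lem}

\begin{proof}
In case (B) this follows from Proposition~\ref{prop:sht}(iii) and
Section~\ref{sec:basic}, applied with $w=v$.

In case (A), consider a point of $Z_0(\FF)$. As in Section~\ref{sec:basic},
iterating $j^{-1}t$ gives a semilinear bijection $\phi$ at $\bar v_1$, and
another at $\bar v_2$. Both preserve volumes. By the definition of $\theta$, the
two chains satisfy
\begin{equation}\label{eq:chains}
L_i\subset\phi L_{i+1}\ \text{ at }\bar v_1,\qquad
\phi L_{i-1}\subset L_i\ \text{ at }\bar v_2 ,
\end{equation}
with quotients of length one. At $\bar v_1$, the inclusions induce maps
$\phi L_i/L_{i-1}\to\phi L_{i+1}/L_i$ between lines. The composite of $n$
consecutive maps is induced by $z$, so it is zero. Hence one of the maps is
zero, which means that $\phi L_i=L_i$ for some $i$. The same argument applies at
$\bar v_2$.

These two stable lattices and their Frobenius twists define a module $\cF$ over
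a maximal order, which agrees with $\cE$ outside $S$ and descends to $\FF_q$. It
satisfies
\[
\cF(-v_1-v_2)\subset\cE\subset\cF(v_1+v_2).
\]
Its degree is bounded. Since $D$ is a division algebra, there are only finitely
many such $\cF$, with or without a trivialization on $N$. For each of them, the
shtukas satisfying these inclusions form a closed subscheme of a product of flag
varieties.
\end{proof}

We fix $N$ large enough for Proposition~\ref{prop:sht}(i) to apply to a bounded
open family containing all the bundles of $\Sht_{c_0}$. The fibre $\Sht_{c_0}$
is then projective. In case (A) this follows from Lemma~\ref{lem:rational}.

A \emph{framing} of $s\in Z_0(\FF)$ is an isomorphism
$\alpha\colon\cE\to\cD\otimes\FF$ over $X\smallsetminus S$, compatible with
Frobenius and with the trivializations. We also require that it preserve volumes
at the points above $S$. Two framings differ by a unit of $\cD$ over
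$X\smallsetminus S$ whose reduced norm is constant and congruent to $1$ modulo
$N$. So the set $\mathrm{Fr}(s)$ of framings is either empty or a torsor under
$\Gamma$.

Along a connected rational family, the set $\mathrm{Fr}(s)$ is constant. On the
fibre product of two such families over $Z_0$, the two descriptions of
$\mathrm{Fr}(s)$ differ by a locally constant bijection, by rigidity. By
Lemma~\ref{lem:rational} and Proposition~\ref{prop:covers}(i), the finite sets
\[
Y_s=\Gamma\backslash\big(\mathrm{Fr}(s)\times E\big)
\]
are therefore the fibres of a cover $Y_E$ of $Z_0$.

\begin{prop}\label{prop:spread}
There is a compact family $\cP\to C$, with a point above $c_0$ at which the fibre
is all of $\Sht_{c_0}$, and a cover $Y$ of $\cP$ whose restriction to $Z_0$ is
$Y_E$.
\end{prop}

\begin{proof}
Let $\cO$ be the henselization of $X^\circ\times X^\circ$ at $c_0$. In case (B)
we take $\cP=\Sht_\cO$, and we extend $Y_E$ to $\Sht_{c_0}$ by
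Corollary~\ref{cor:lefschetz}.

In case (A), let $U$ be a quasi-projective open subscheme of $\Sht_\cO$
containing the closed fibre, and let $\overline U$ be a projective closure. The
closed fibre of $U$ is projective, so it is open and closed in that of
$\overline U$. By Proposition~\ref{prop:covers}(ii), it is the closed fibre of an
open and closed subscheme $\cP$ of $\overline U$. The complement
$\cP\smallsetminus U$ is proper and has empty closed fibre, so $\cP\subset U$.

In both cases $\cP$ is projective and flat, with geometrically reduced fibres,
by Proposition~\ref{prop:sht}. The cover of its closed fibre extends to $\cP$ by
Proposition~\ref{prop:covers}(ii). All these objects are defined over a
connected \'etale neighbourhood $C$ of $c_0$.
\end{proof}

\subsection{Extending the action}

\begin{prop}\label{prop:extend}
For all but finitely many places $w$, the action of $\Gamma$ on $E$ extends to
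$\Gamma^w$.
\end{prop}

\begin{proof}
The image of $C$ is a dense open subset of $X^\circ\times X^\circ$. It meets one
of the infinitely many curves $x=\tau^ey$, and so it contains all but finitely
many points of that curve. Hence, for almost all $w\notin R\cup S\cup N$, there
is a point of $C$ with both legs above $w$. Fix such a place. By
Theorem~\ref{thm:isogenies}, the cover $Y_E$ has a $w$-structure.

A framed point of $Z_0$ is determined by its lattices above $S$. Let
$\mathcal{M}$ be the following set of lattice data.
\begin{itemize}
\item In case (B), $\mathcal{M}$ consists of all the pairs $(M,M')$ at $\bar v$
given by framed points. It is the union of the varieties $Z_\Lambda$ over the
vertices of the building of $\SL_n(F_v)$.
\item In case (A), $\mathcal{M}$ consists of the pairs of rational chains, at
$\bar v_1$ and $\bar v_2$, whose members $L_0$ have the volume of the standard
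ones. These are the pairs of chambers in two buildings.
\end{itemize}
The group $\prod_{u\in S}\G(F_u)$ acts on $\mathcal{M}$. Any two elements of
$\mathcal{M}$ are joined by a sequence of connected families of framed points.
In case (B) this holds because the building is connected. In case (A), two
adjacent chambers differ in one lattice $L_i$. Letting $L_i$ vary between the
rational lattices $L_{i-1}$ and $L_{i+1}$ gives a projective line which joins
them and on which \eqref{eq:chains} holds.

For $r\in\mathcal{M}$, let $s(r)$ be the corresponding shtuka. Its framing
identifies $Y_{s(r)}$ with $E$. For $\gamma\in\Gamma^w$, left multiplication by
$\gamma$ is a $w$-isogeny $s(r)\to s(\gamma r)$. The $w$-structure thus gives a
permutation
\[
\rho_r(\gamma)\colon E=Y_{s(r)}\longrightarrow Y_{s(\gamma r)}=E .
\]
This construction also makes sense along any connected family of framed points.
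There it is an isomorphism between trivial covers, so it is constant. Hence
$\rho(\gamma)=\rho_r(\gamma)$ does not depend on $r$.

Compatibility with composition gives
$\rho_r(\gamma'\gamma)=\rho_{\gamma r}(\gamma')\rho_r(\gamma)$, so $\rho$ is an
action of $\Gamma^w$ on $E$. If $\gamma\in\Gamma$, the isogeny is an isomorphism
of shtukas. It then acts as the identity on the common fibre, while the framing
changes from $\alpha$ to $\gamma\alpha$. By the definition of $Y_s$, the
permutation $\rho(\gamma)$ is the given action of $\gamma$ on $E$.
\end{proof}

\subsection{Main results}

We can now prove the theorem of the introduction.

\begin{thm}\label{thm:main}
Let $D$ be a central division algebra of degree $n\geq2$ over a global function
field, and let $\G=\SL_1(D)$. Let $S$ be a finite set of places, at none of
which $D$ remains a division algebra. If $\mathrm{(A)}$ or $\mathrm{(B)}$ holds,
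then $\G(\cO_S)$ has the congruence subgroup property.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:enlarge} we may assume that $S=\{v_1,v_2\}$ or $S=\{v\}$. A
subgroup of finite index in $\G(\cO_S)$ contains a normal subgroup $\Gamma'$ of
finite index in $\Gamma$. By Proposition~\ref{prop:extend}, the quotient
$E=\Gamma/\Gamma'$ satisfies the hypothesis of
Proposition~\ref{prop:criterion}. So $\Gamma'$ contains a congruence subgroup.
\end{proof}

If $D$ remains a division algebra at $u$, then $\{m\,\mathrm{inv}_u(D)\}\geq1/n$
for $0<m<n$. If $n$ is prime, $D$ either splits or remains a division algebra at
each place. This gives the first of the following consequences.

\begin{cor}
Assume that $n$ is prime and that $\G$ is isotropic at every place of $S$. Then
$\G(\cO_S)$ has the congruence subgroup property if $|S|\geq2$. The same is true
if $|S|=1$, $n\geq3$ and $D$ ramifies at more than $n$ places. In particular,
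Serre's conjecture holds for all quaternion division algebras over global
function fields.
\end{cor}

For the second, take $F=\FF_q(z)$ and $S=\{(z)\}$. Let $D$ have invariant $1/n$
at $2n$ other places and be split elsewhere.

\begin{cor}
For every prime power $q$ and every $n\geq3$, the group $\SL_n(\FF_q((z)))$
contains a cocompact arithmetic lattice with the congruence subgroup property.
\end{cor}

\begin{rmk}\label{rmk:left}
The inequalities in (B) are used only to make $\Sht$ proper. When they fail and
$S$ contains a single split place, we prove nothing. This happens, for example,
for algebras ramified at two places only. We do not treat sets $S$ containing no
split place, which occur only for composite $n$, nor the outer forms of type A.
The condition $n\geq3$ in (B) cannot be removed: for $n=2$ and $|S|=1$, the
group $\G(\cO_S)$ is virtually free.
\end{rmk}

\begin{thebibliography}{99}
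\small
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence
subgroup problem for $\SL_n$ ($n\geq3$) and $\mathrm{Sp}_{2n}$ ($n\geq2$),
\emph{Publ. Math. IH\'ES} 33 (1967).
\bibitem{Bo} P. Boyer, Sur la torsion dans la cohomologie des vari\'et\'es de
Shimura de Kottwitz--Harris--Taylor, \emph{J. Inst. Math. Jussieu} 18 (2019).
\bibitem{Dr} V. Drinfeld, Coverings of $p$-adic symmetric domains,
\emph{Funct. Anal. Appl.} 10 (1976).
\bibitem{Du} O. Dudas, Coxeter orbits and Brauer trees II, arXiv:1011.5478.
\bibitem{FL} W. Fulton and R. Lazarsfeld, Connectivity and its applications in
algebraic geometry, in \emph{Lecture Notes in Math.} 862, Springer, 1981.
\bibitem{GK} W. Goldring and J.-S. Koskivirta, Strata Hasse invariants, Hecke
algebras and Galois representations, \emph{Invent. Math.} 217 (2019).
\bibitem{GH} U. G\"ortz and X. He, Basic loci of Coxeter type in Shimura
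varieties, \emph{Camb. J. Math.} 3 (2015).
\bibitem{Ha} G. Harder, \"Uber die Galoiskohomologie halbeinfacher
algebraischer Gruppen III, \emph{J. Reine Angew. Math.} 274/275 (1975).
\bibitem{Ih} Y. Ihara, On modular curves over finite fields, in \emph{Discrete
subgroups of Lie groups and applications to moduli}, Oxford Univ. Press, 1975.
\bibitem{It} T. Ito, Hasse invariants for some unitary Shimura varieties,
\emph{Oberwolfach Reports} 2 (2005).
\bibitem{Laf} L. Lafforgue, Chtoucas de Drinfeld et conjecture de
Ramanujan--Petersson, \emph{Ast\'erisque} 243 (1997).
\bibitem{Lau} E. Lau, On degenerations of $\mathcal{D}$-shtukas, \emph{Duke
Math. J.} 140 (2007).
\bibitem{LRS} G. Laumon, M. Rapoport and U. Stuhler, $\mathcal{D}$-elliptic
sheaves and the Langlands correspondence, \emph{Invent. Math.} 113 (1993).
\bibitem{Lu} G. Lusztig, Coxeter orbits and eigenspaces of Frobenius,
\emph{Invent. Math.} 38 (1976).
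\bibitem{Pr} G. Prasad, Strong approximation for semi-simple groups over
function fields, \emph{Ann. of Math.} 105 (1977).
\bibitem{PR1} G. Prasad and A. Rapinchuk, Developments on the congruence
subgroup problem after the work of Milnor, Bass and Serre, in \emph{Collected
papers of John Milnor V}, Amer. Math. Soc., 2010.
\bibitem{PR2} G. Prasad and A. Rapinchuk, On the congruence kernel for simple
algebraic groups, \emph{Proc. Steklov Inst. Math.} 292 (2016).
\bibitem{Ra} M. S. Raghunathan, On the congruence subgroup problem I, II,
\emph{Publ. Math. IH\'ES} 46 (1976) and \emph{Invent. Math.} 85 (1986).
\bibitem{Rap} A. Rapinchuk, The Margulis--Platonov conjecture for $\SL_{1,D}$
and $2$-generation of finite simple groups, \emph{Math. Z.} 252 (2006).
\bibitem{RSS} A. Rapinchuk, Y. Segev and G. Seitz, Finite quotients of the
multiplicative group of a finite dimensional division algebra are solvable,
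\emph{J. Amer. Math. Soc.} 15 (2002).
\bibitem{RZ} M. Rapoport and T. Zink, \emph{Period spaces for $p$-divisible
groups}, Ann. of Math. Studies 141, Princeton, 1996.
\bibitem{Se} J.-P. Serre, Le probl\`eme des groupes de congruence pour $\SL_2$,
\emph{Ann. of Math.} 92 (1970).
\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.
\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux} (SGA 2),
North-Holland, 1968.
\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des
topos et cohomologie \'etale des sch\'emas} (SGA 4), Lecture Notes in Math. 305,
Springer, 1973.
\bibitem{Sp} M. Spie\ss, Twists of Drinfeld--Stuhler modular varieties,
\emph{Doc. Math.}, extra volume (2010).
\bibitem{St} U. Stuhler, $p$-adic homogeneous spaces and moduli problems,
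\emph{Math. Z.} 192 (1986).
\bibitem{Va} Y. Varshavsky, Moduli spaces of principal $F$-bundles,
\emph{Selecta Math.} 10 (2004).
\bibitem{VW} I. Vollaard and T. Wedhorn, The supersingular locus of the Shimura
variety of $\mathrm{GU}(1,n-1)$ II, \emph{Invent. Math.} 184 (2011).
\end{thebibliography}

\end{document}
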